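\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[a4paper,centering]{geometry}
\usepackage{hyperref}

\newtheorem{teor}{Theorem}[section]
\newtheorem{prop}[teor]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[teor]{Definition}
\theoremstyle{remark}
\newtheorem{rk}[teor]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\eps{\varepsilon}
\def\one{\mathbf{1}}
\def\dd{\mathsf{d}}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\title{Mean curvature evolutions in random microstructures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the macroscopic behavior of sets in $\R^d$ moving by mean curvature under a smooth, centered random forcing term $\eps^{-a}g(x/\eps)$, with $0\le a<1$. If $a<(d-1)/4$, then in every stationary medium with finite range of dependence the oscillations average out, and the evolutions converge to the homogeneous flow, also past singularities. This exponent is sharp: if $a>(d-1)/4$, then in Poisson and Gaussian media every set is frozen in the limit.
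\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper deals with the limit, as $\eps\to0$, of sets in $\R^d$, $d\ge2$, whose boundary moves by
\begin{equation}\label{law}
v=-\kappa+F+\sigma\, g\Bigl(\frac x\eps\Bigr).
\end{equation}
Here $v$ is the outer normal velocity, $\kappa$ is the mean curvature, $F$ is a constant, and $g$ is a stationary random field with zero mean. The amplitude $\sigma=\sigma_\eps$ may diverge, and we always assume that
\begin{equation}\label{amp}
0\le\sigma\le\eps^{-a}\qquad\text{for some } a\in[0,1).
\end{equation}

The law \eqref{law} is the gradient flow of the energy
\[
P(E)-F|E|-\sigma\int_E g\Bigl(\frac x\eps\Bigr)\,dx ,
\]
where $P$ is the perimeter. In the whole range \eqref{amp} the last term is negligible with respect to $P(E)+|E|$ (see \eqref{good}), so that the limit energy does not detect the medium. The question is whether the limit motion does.

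For periodic media, Malusa and Novaga \cite{MN} showed that it can. They studied the planar crystalline version of \eqref{law} with $\sigma=1$, starting from rectangles in a chessboard, and found pinned edges which the limit energy does not predict; layered media are treated in \cite{BMN}. They remarked that a general picture of the effects of microstructure on geometric motions was lacking, and asked about the isotropic flow. For that flow, convergence is proved in \cite{CNV,Ja} for graphs in layered media, and in \cite{BCN} for a layered problem with $\sigma=1/\eps$. A formal analysis in \cite{CNV} predicts, for general periodic $g$, a limit law which is discontinuous in the normal. Arbitrary initial sets are considered in \cite{Mo}, for periodic equations under which hyperplanes do not move.

For random media, the homogenization results we are aware of concern the law $v=-\eps\kappa+g(x/\eps)$. Its limit is of first order, and one needs assumptions which force the fronts to advance \cite{AC,Fe,FI1,FI2}. Pinning at a fixed scale of the medium is proved in \cite{DDS,DJS}, and the critical force for dilute strong obstacles is found in \cite{CDO}. We know of no earlier result identifying the limit of \eqref{law} for closed fronts in a random medium, even for $d=2$ and $\sigma=1$.

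\smallskip

We show that for $\sigma=\eps^{-a}$ the effective law is
\[
v=-\kappa+F\quad\text{if } a<\frac{d-1}4,\qquad\qquad v=0\quad\text{if } a>\frac{d-1}4 .
\]
This is the main result of the paper, and it is contained in Theorems \ref{t:hom} and \ref{t:freeze}. Both hold for arbitrary compact initial sets and on all bounded time intervals, in the level set sense. The first one covers every smooth stationary medium with finite range of dependence. The second one covers monotone local functions of a Poisson process and a class of Gaussian fields. In particular, a bounded random forcing term of this kind acts only through its average, in contrast with the chessboard. The threshold is $a=1/4,\,1/2,\,3/4$ for $d=2,3,4$, while for $d\ge5$ averaging takes place in the whole range \eqref{amp}.

The exponent is the one suggested by the heuristic theory of collective pinning \cite{LO,IM}. A front needs a time of order $\eps$ to cross one layer of cells, and in this time curvature couples points at distance $\sqrt\eps$. A patch of this size meets $\eps^{-(d-1)/2}$ cells, hence it feels an average force of order $\sigma\eps^{(d-1)/4}$.

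Below the threshold we construct foliations whose leaves are almost stationary, by a Newton iteration over finitely many length scales. Correcting along the current leaves is in the spirit of Moser's theory of minimal foliations \cite{Mos}, with the central limit scaling in place of a Diophantine condition. The foliations then serve as perturbed test functions \cite{Ev}. Above the threshold we use the fact that the medium ahead of an expanding front is independent of its past. A statistically mild change of this part of the medium would force a moving front to dissipate too much energy. This is a dynamical relative of the argument of Aizenman and Wehr \cite{AW}. For related static problems, see \cite{DEHP}.

We do not identify the limit at the critical amplitude $\sigma\sim\eps^{-(d-1)/4}$. Moreover, freezing is proved on bounded macroscopic time intervals, and we make no claim about infinite times at fixed $\eps$.

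\smallskip

The paper is organized as follows. Section \ref{s:sett} describes the media and the notion of evolution. In Section \ref{s:corr} we construct the approximate correctors. In Section \ref{s:cal} we calibrate expanding fronts and estimate their dissipation. Section \ref{s:motion} contains the two convergence theorems.

\section{Setting of the problem}\label{s:sett}

\subsection*{Notation}
We set $n=d-1$ and $\delta=\eps\sigma$. The perimeter of $E$ in an open set $O$ is $P(E;O)$, and $\kappa[U]=\dive(\nabla U/|\nabla U|)$. The constants $C,c>0$ do not depend on $\eps$, which is always taken small enough. An event has \emph{overwhelming probability} if its complement has probability $O(\eps^N)$ for every $N$.

In $\R^{d'}$, $d'\in\{n,d\}$, we fix a radial mollifier $\rho\ge0$ supported in $B_1$, and set $\rho_r=r^{-d'}\rho(\cdot/r)$. If $\Gamma$ is the fundamental solution of the Laplacian, the kernel $K_r=\Gamma-\Gamma*\rho_r$ is supported in $B_r$, and
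\[
\Delta(K_r*X)=X-\rho_r*X .
\]
Moreover $|\nabla K_r(y)|\le C|y|^{1-d'}$ and, for $r\ge1$,
\begin{equation}\label{kern}
\|K_r\|_{L^1}\le Cr^2,\qquad \|\nabla K_r\|_{L^1}\le Cr,\qquad \|\nabla^2(K_r-K_1)\|_{L^1}\le C\log(2r).
\end{equation}
The first two bounds follow by scaling, and the last one from $|\nabla^2\Gamma*\rho_r|\le C(r+|y|)^{-d'}$.

\subsection*{The random medium}
Throughout the paper we assume the following.
\begin{itemize}
\item[(H1)] $g$ is smooth, and $\E|\nabla^kg(0)|^p<\infty$ for all $k\ge0$ and $p\ge1$.
\item[(H2)] The law of $g$ is invariant under all translations of $\R^d$, and $\E g(0)=0$.
\item[(H3)] $g$ has finite range of dependence: for some $r_0$, its restrictions to any two sets at distance larger than $r_0$ are independent.
\end{itemize}
For the freezing result we also need a nondegeneracy condition.
\begin{itemize}
\item[(H4)] One of the following holds.
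\begin{itemize}
\item[(P)] $g(x)=\mathsf G(\xi-x)$, where $\xi$ is a homogeneous Poisson point process, and $\mathsf G$ depends only on the points in $B_1$, is monotone with respect to inclusion, and is not almost surely constant.
\item[(G)] $g=b*\xi$, where $\xi$ is a Gaussian white noise and $b\in C_c^\infty(B_1)$, $b\ge0$, $b\not\equiv0$.
\end{itemize}
\end{itemize}
These assumptions are invariant under $g\mapsto-g$. After subtracting the mean, (P) includes sums of smooth obstacles centered at the points of $\xi$. It also includes mollifications of the two--phase medium equal to $\beta$ on the balls of radius $1/2$ centered at these points, and to $\alpha<\beta$ elsewhere.

We shall use the following consequence of the Marcinkiewicz--Zygmund inequality. If $X$ is a centered stationary field on $\R^{d'}$ with range of dependence at most $\ell$, then for $p\ge2$
\begin{equation}\label{MZ}
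\|\mathsf k*X(x)\|_{L^p(\P)}\le C_p\|X(0)\|_{L^p(\P)}\Bigl(\sum_Q\|\mathsf k\|_{L^1(Q)}^2\Bigr)^{1/2},
\end{equation}
where $Q$ runs over a grid of cubes of side $\ell$. Indeed, the integrals over the cubes split into boundedly many families of independent centered variables.

The next notation is borrowed from random matrix theory.

\begin{Definition}[Stochastic domination]
Let $X$ be a smooth random field on $\R^d$ and $m>0$ a number, both depending on $\eps$. We write $X\prec m$ if, for all $k$, $p$ and $\eta>0$,
\[
\sup_x\|\nabla^kX(x)\|_{L^p(\P)}\le C_{k,p,\eta}\,\eps^{-\eta}m .
\]
\end{Definition}

\begin{rk}\label{r:prec}
By the Sobolev inequality on unit balls, used with $p$ large, the same bound holds for the $C^k$ norm of $X$ on any ball of radius $\eps^{-C}$. In particular, this norm is at most $\eps^{-\eta}m$ with overwhelming probability. The relation $\prec$ is compatible with sums and products, and is preserved by differentiation. If $X\prec m\le1$, and $h$ has bounded derivatives on a fixed ball centered at $0$ which contains the range of $X$, then $h(X)-h(0)\prec m$.
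\end{rk}

\subsection*{Forced flows}
The level set formulation of $v=-\kappa+f(x)$ is
\begin{equation}\label{lse}
\partial_tu=|\nabla u|\bigl(\kappa[u]+f(x)\bigr).
\end{equation}
If $f$ is bounded and Lipschitz, the comparison principle holds for \eqref{lse}. For every continuous $u_0$ which is constant outside a compact set there is then a unique viscosity solution with the same property, locally uniformly in time \cite{BSS,Gi}. At points where a test function $\phi$ has vanishing gradient, a subsolution only needs to satisfy $\phi_t\le0$ when also $\nabla^2\phi=0$ \cite{BG}.

We denote by $u^\eps$ the solution with $f=F+\sigma g(\cdot/\eps)$ and initial datum $u_0$. By (H1) and (H2), $g$ almost surely grows sublinearly. Hence bounded sets stay bounded, and on each bounded time interval $f$ can be truncated far away.

\begin{Definition}[Subflow]
A closed set $E\subset\R^d\times[0,\infty)$, with time sections $E_t$, is a \emph{subflow} if $\one_E$ is a viscosity subsolution of \eqref{lse}.
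\end{Definition}

We recall the following standard properties \cite{BSS,Gi}.
\begin{itemize}
\item[(F1)] The sets $\{u\ge c\}$ of a solution are subflows. Among the subflows starting from a closed set with compact boundary there is a largest one, the \emph{level set flow}. It has the semigroup property and it increases with $f$.
\item[(F2)] Let $\Psi$ be smooth, and let its restriction to $E\cap\{t\le t_0\}$ have a local maximum at $(x_0,t_0)$, with $t_0>0$. At this point
$-\Psi_t\le|\nabla\Psi|(f-\kappa[\Psi])$ if $\nabla\Psi\ne0$, and $\Psi_t\ge0$ if $\nabla\Psi=0$ and $\nabla^2\Psi=0$.
\item[(F3)] Every point of $E$ at a positive time is a limit of points of $E$ at earlier times.
\item[(F4)] If $\ell$ is the Lipschitz constant of $f$ and $\gamma>0$, the sets $E_t+\overline B_{\gamma e^{-\ell t}}$ form a subflow.
\end{itemize}

\section{Approximate correctors}\label{s:corr}

In this section we assume $a<n/4$, and we set
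\[
\omega=\min\Bigl\{1-a,\,1-\frac{4a}n\Bigr\},\qquad \theta=\frac{\omega}{10n},\qquad \lambda=\eps^{\omega/2},\qquad M=\eps^{-\theta}.
\]
Until Proposition \ref{p:curved} lengths are measured in units of $\eps$, so that the oscillating force is $\delta g$. We write $x=(y,z)\in\R^n\times\R$, and convolutions act on $y$ only.

\begin{Definition}[Almost flat foliation]
A random function $U=z+\chi$ is an \emph{almost flat foliation} if $\chi\prec\lambda$ and, for every realization, $\|\chi\|_{C^1(\R^d)}\le C/|\log\eps|$.
\end{Definition}

For such a $U$, the map $\Phi(y,z)=(y,U(y,z))$ is a diffeomorphism which flattens the level sets. It transforms the vector fields
\[
D_i=\partial_{y_i}-\frac{U_{y_i}}{U_z}\,\partial_z\quad(1\le i\le n),\qquad D_0=\frac1{U_z}\,\partial_z
\]
into the coordinate ones, so that they commute. We write $D=(D_1,\dots,D_n)$, and we define the convolution along the leaves by
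\[
\mathsf k\star X=\bigl(\mathsf k*(X\circ\Phi^{-1})\bigr)\circ\Phi .
\]
Thus $D_i(\mathsf k\star X)=\mathsf k\star D_iX=(\partial_i\mathsf k)\star X$ for $1\le i\le n$.

The maps $\Phi^{\pm1}$ move points by less than $1$, and $\Phi^{\pm1}-\mathrm{id}\prec\lambda$. By the chain rule and Remark \ref{r:prec}, $X\prec m$ implies $X\circ\Phi^{\pm1}-X\prec\lambda m$. Hence, if $X\prec m$ and $1\le r\le\eps^{-C}$,
\begin{equation}\label{conv}
\mathsf k\star X\prec\|\mathsf k\|_{L^1}m,\qquad \mathsf k\star X-\mathsf k*X\prec\lambda\|\mathsf k\|_{L^1}m,\qquad \nabla^2K_r\star X\prec m .
\end{equation}
For the last bound, write $K_r=K_1+(K_r-K_1)$, move the derivatives from $K_1$ onto $X$, and use \eqref{kern}.

\begin{prop}[Correction step]\label{p:step}
Let $U=z+\chi$ be an almost flat foliation, and let $r\ge1$ and $m\ge\eps^C$ satisfy $mr^2\le\lambda^{1/2}$. Let $\psi_0$ be a field with
\[
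\psi_0\prec mr^2,\qquad D\psi_0\prec mr,\qquad D\cdot D\psi_0\prec m .
\]
Then there is a field $\psi$ such that $\|\psi\|_{C^1(\R^d)}\le C/|\log\eps|$, $\psi-\psi_0\prec\lambda mr^2$, and
\begin{equation}\label{step}
\kappa[U+\psi]-\kappa[U]-D\cdot D\psi_0\prec m(\lambda+mr^2).
\end{equation}
The value $\psi(x)$ is obtained from the restrictions of $\chi$ and $\psi_0$ to $B_{Cr}(x)$, by a rule which commutes with translations.
\end{prop}

\begin{proof}
Let $\mathbf n(p)=p/|p|$, and let $\mathsf a$ be the upper left $n\times n$ block of the matrix $\nabla\mathbf n(\nabla U)/U_z$. Then $\mathsf a-I\prec\lambda$.

\smallskip
\noindent Step 1 (linear equation). Define recursively
\[
q_j=(\mathsf a-I)D\psi_j,\qquad \psi_{j+1}=\psi_0-K_r\star(D\cdot q_j).
\]
By \eqref{kern}, \eqref{conv} and induction,
\[
D\psi_j\prec mr,\qquad q_j\prec\lambda mr,\qquad \psi_j-\psi_0\prec\lambda mr^2,\qquad q_{j+1}-q_j\prec\lambda^{j+2}mr .
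\]
Moreover
\[
D\cdot(\mathsf aD\psi_{j+1})=D\cdot D\psi_0+D\cdot(q_{j+1}-q_j)+\sum_{i=1}^n(\partial_i\rho_r)\star (q_j)_i ,
\]
and $\|\nabla\rho_r\|_{L^1}\le C/r$. We fix $j$, independent of $\eps$, with $\lambda^{j+1}r\le1$. Then $\hat\psi=\psi_{j+1}$ satisfies
\begin{equation}\label{lin}
\hat\psi-\psi_0\prec\lambda mr^2,\qquad D\hat\psi\prec mr,\qquad D\cdot(\mathsf aD\hat\psi)-D\cdot D\psi_0\prec\lambda m .
\end{equation}

\smallskip
\noindent Step 2 (cut--off). Let $\mathcal G$ be the set of points $x$ with $\|\hat\psi\|_{C^1(B_1(x))}\le1/|\log\eps|$. Let $\psi$ be the product of $\hat\psi$ and of the mollification of $\one_{\mathcal G}$, in $\R^d$, at scale $1$. Then $\|\psi\|_{C^1}\le C/|\log\eps|$ for every realization. Since $\hat\psi\prec\lambda^{1/2}$, each point belongs to $\mathcal G$ with overwhelming probability. Therefore $\psi-\hat\psi\prec\eps^N$ for every $N$, and $\psi$ also satisfies \eqref{lin}. The last assertion of the statement is clear from the construction.

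\smallskip
\noindent Step 3 (nonlinear terms). Let $\vartheta=1+D_0\psi$. We have $\nabla(U+\psi)=\vartheta\nabla U+(D\psi,0)$. Since $\mathbf n$ is $0$--homogeneous, Taylor's formula gives
\[
\mathbf n(\nabla U+\nabla\psi)-\mathbf n(\nabla U)-V\prec m^2r^2,\qquad V:=\vartheta^{-1}\,\nabla\mathbf n(\nabla U)\,(D\psi,0).
\]
The field $V=(V',V_d)$ is orthogonal to $\nabla U$. For such fields a direct computation gives $\dive V=U_z\,D\cdot(V'/U_z)$. As $D\vartheta=D_0D\psi$, we get
\[
\dive V=U_z\,D\cdot(\vartheta^{-1}\mathsf aD\psi)=\frac{U_z}{\vartheta}\,D\cdot(\mathsf aD\psi)-\frac{U_z}{\vartheta^2}\,D_0D\psi\cdot\mathsf aD\psi .
\]
The last term is $\prec m^2r^2$, and $U_z/\vartheta-1\prec\lambda+mr^2$. Now \eqref{step} follows from \eqref{lin}.
\end{proof}

\begin{prop}[Flat fronts]\label{p:flat}
There is an almost flat foliation $U$ with $\kappa[U]-\delta g\prec\eps^{1+\theta}$.
\end{prop}

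\begin{proof}
Set $\ell_j=M^j$ and $m_j=\eps^{1-a}\ell_j^{-n/2}$. Let $J$ be the first index with $m_J\le\eps/M$; it does not depend on $\eps$. For $j<J$ we have $\ell_j^{n/2}<M\eps^{-a}$. Distinguishing the cases $n\le4$ and $n>4$, we find
\begin{equation}\label{scales}
m_j\ell_{j+1}^2=M^2\eps^{1-a}\ell_j^{(4-n)/2}\le M^5\eps^{\omega}\le\lambda\le M^{-n/2}.
\end{equation}

We construct, for $0\le j\le J$, almost flat foliations $U_j=z+\chi_j$ such that
\[
R_j:=\kappa[U_j]-\delta g\prec m_j ,
\]
and such that $\chi_j(x)$ is obtained from the restriction of $g$ to $B_{C\ell_j}(x)$ by a rule which commutes with translations. We start with $\chi_0=0$.

Given $U_j$ with $j<J$, we apply Proposition \ref{p:step} with $m=m_j$, $r=\ell_{j+1}$ and $\psi_0=-K_r\star R_j$. This is allowed by \eqref{kern}, \eqref{conv} and \eqref{scales}, and
\[
D\cdot D\psi_0=-R_j+\rho_r\star R_j .
\]
Then $U_{j+1}=U_j+\psi$ is an almost flat foliation with the required dependence on $g$. By \eqref{step}, \eqref{conv} and \eqref{scales},
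\[
R_{j+1}-\rho_r*R_j\prec\lambda m_j\le m_{j+1}.
\]
The field $R_j$ is stationary and has range of dependence $C\ell_j$. It is also centered, because $g$ is centered and $\kappa[U_j]$ is the divergence of a stationary vector field. The same holds for its derivatives. Applying \eqref{MZ} on horizontal hyperplanes, we obtain
\[
\rho_r*R_j\prec(\ell_j/r)^{n/2}m_j=m_{j+1}.
\]
This completes the induction, and we take $U=U_J$.
\end{proof}

We now bend the leaves and go back to macroscopic variables. Let $r_\eps=\eps^{1/2+\omega/8}$.

\begin{prop}[Curved fronts]\label{p:curved}
For every $\Lambda>0$ the following holds with overwhelming probability. For all $x_0\in B_\Lambda$, all unit vectors $e$, and all symmetric matrices $A$ with $Ae=0$ and $|A|\le\Lambda$, there is a smooth function $W$ such that, on $\overline B_{r_\eps}(x_0)$,
\begin{gather*}
\bigl|W(x)-e\cdot(x-x_0)-\tfrac12A(x-x_0)\cdot(x-x_0)\bigr|\le\eps^{\theta/2}r_\eps^2,\\
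|\nabla W(x)-e|+\bigl|\kappa[W](x)-\sigma g(x/\eps)-\tr A\bigr|\le\eps^{\theta/2}.
\end{gather*}
\end{prop}

\begin{proof}
Fix first $(x_0,e,A)$. Rigid motions preserve (H1)--(H3), with uniform constants, so we may assume that $x_0=0$ and that $e$ is the vertical direction. Let $r=r_\eps/\eps$, so that $\eps r^2=\lambda^{1/2}\le\eps^\theta$. Let $U$ be given by Proposition \ref{p:flat}, and apply Proposition \ref{p:step} with $m=\eps$ and
\[
\psi_0(y)=\tfrac\eps2\,(Ay\cdot y)\,\zeta(y/r),
\]
where $\zeta\in C_c^\infty(\R^n)$ equals $1$ on $B_2$. Since $\psi_0$ does not depend on $z$, we have $D\psi_0=\nabla_y\psi_0$ and $D\cdot D\psi_0=\Delta_y\psi_0$. We obtain
\[
U+\psi-z-\psi_0\prec\lambda,\qquad \kappa[U+\psi]-\delta g-\Delta_y\psi_0\prec\eps^{1+\theta}.
\]
Set $W(x)=\eps(U+\psi)(x/\eps)$, and note that $\eps\lambda=\lambda^{1/2}r_\eps^2$. By Remark \ref{r:prec}, with overwhelming probability the stated bounds hold on $B_{2r_\eps}$, with $\eps^{2\theta/3}$ in place of $\eps^{\theta/2}$.

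These estimates are uniform in $(x_0,e,A)$. They therefore hold simultaneously on a net of mesh $\eps^3$ in the set of parameters, which has polynomially many points. For general parameters we use the function associated with the nearest point of the net.
\end{proof}

\section{Calibration of expanding fronts}\label{s:cal}

In this section we only assume \eqref{amp} on the amplitude. We measure lengths in units of $\eps$ and times in units of $\eps^2$, so that \eqref{law} becomes $v=-\kappa+\eps F+\delta g$. We fix $r>0$, and set $L=r/\eps$ and $B=B_L(0)$.

In order to control all fronts entering $B$, we use one which never recedes. Let $f$ be the truncation at the levels $\pm1$ of
\[
\max\{\eps F+\delta g(x),\ |x|-L+1\}.
\]
This function is Lipschitz and nondecreasing in $g$. It equals $1$ outside $B$, and it is at least $1/2$ outside $B_{L-1/2}$. Let $E$ be the level set flow of $E_0=\R^d\setminus B$ with forcing term $f$, and set
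\[
w(x)=\inf\{t:\ x\in E_t\},\qquad \Omega=\{0<w<\infty\}\subset B,\qquad \dd_t=\dist(\cdot,E_t).
\]

The following result is a forced version of known properties of mean convex flows, see \cite{MS}. The quartic inf--convolution in its proof is taken from \cite{JJ}.

\begin{prop}[Calibration]\label{p:cal}
The following hold for every realization of $g$.
\begin{itemize}
\item[(i)] $E_t=\{w\le t\}$, the set $\{w<\infty\}$ is open, and $w$ is locally Lipschitz in it.
\item[(ii)] If $f'$ is obtained from another medium, and $f'=f$ in a neighborhood of $E_t$, then the corresponding flow satisfies $E'_s=E_s$ for $s\le t$.
\item[(iii)] $\nabla w\ne0$ a.e.\ in $\Omega$. Setting $\nu=\nabla w/|\nabla w|$, the distribution $\mu=f-\dive\nu$ is a Radon measure in $\Omega$, and $\mu\ge|\nabla w|^{-1}dx$.
\end{itemize}
\end{prop}

\begin{proof}
(i) The sets $\R^d\setminus B_{L-s/2}$, $0\le s\le1$, form a subflow, so that $E_s\supset E_0+\overline B_{s/2}$. By (F1) and (F4), $E_{t+s}\supset E_t+\overline B_{se^{-\ell t}/2}$, and the assertions follow.

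(ii) Up to time $t$, $E$ is a subflow for $f'$, hence $E_s\subset E'_s$. Conversely, as long as $E'_s$ stays in the given neighborhood it is a subflow for $f$, hence it is contained in $E_s$. Since $E'$ is closed and satisfies (F3), it cannot leave the neighborhood up to time $t$.

(iii) If a smooth function $\varphi$ touches $w$ from below at a point of $\Omega$, we can apply (F2) to $\varphi(x)-t$. We find that $\nabla\varphi$ and $\nabla^2\varphi$ do not both vanish, and that $|\nabla\varphi|(f-\kappa[\varphi])\ge1$ if $\nabla\varphi\ne0$.

In a relatively compact open subset of $\Omega$ consider
\[
w_\eta(x)=\min_y\bigl\{w(y)+|x-y|^4/\eta\bigr\},
\]
where $y$ ranges in a slightly larger compact subset of $\Omega$. For small $\eta$ these functions are semiconcave and uniformly Lipschitz, and they converge uniformly to $w$. Let $x$ be a point of twice differentiability, $y$ a minimizer, and $p=\nabla w_\eta(x)$. Then $|p|=4|x-y|^3/\eta$ and $\nabla^2w_\eta(x)\le C_\eta|p|^{2/3}I$. Moreover $(p,\nabla^2w_\eta(x))$ belongs to the subjet of $w$ at $y$. Since $\nabla^2w_\eta=0$ a.e.\ on $\{\nabla w_\eta=0\}$, this set is negligible, and
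\[
|p|\,\kappa[w_\eta]\le(f+o_\eta(1))|p|-1\qquad\text{a.e.}
\]
For $\gamma>0$ let $\langle p\rangle=(\gamma^2+|p|^2)^{1/2}$. Almost everywhere we have
\[
\dive\frac{p}{\langle p\rangle}=\frac{|p|\,\kappa[w_\eta]}{\langle p\rangle}+\frac{\gamma^2}{\langle p\rangle^3}\,\frac{\nabla^2w_\eta\,p\cdot p}{|p|^2}\le\frac{(f+o_\eta(1))|p|-1+C_\eta\gamma^{2/3}}{\langle p\rangle}.
\]
By semiconcavity, mollification and Fatou's lemma, this inequality also holds in the sense of distributions. Letting $\gamma\to0$ we obtain, with $\nu_\eta=\nabla w_\eta/|\nabla w_\eta|$,
\[
\dive\nu_\eta+|\nabla w_\eta|^{-1}\le f+o_\eta(1).
\]
In particular $\dive\nu_\eta$ is bounded above, hence locally bounded as a measure. Let $\nu$ be a weak$^*$ limit of $\nu_\eta$. An integration by parts shows that $\nu_\eta\cdot\nabla(w_\eta-w)\to0$ in distributions, so that $|\nabla w_\eta|\rightharpoonup\nu\cdot\nabla w$. By lower semicontinuity $|\nabla w|\le\nu\cdot\nabla w$, and equality holds because $|\nu|\le1$. Since $s\mapsto1/s$ is convex, we conclude that $\dive\nu+|\nabla w|^{-1}\le f$. Thus $\nabla w\ne0$ and $\nu=\nabla w/|\nabla w|$ a.e.
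\end{proof}

We regard $\mu$ as the energy dissipated by the front. By approximation,
\begin{equation}\label{weak}
\int\varphi\,d\mu=\int\bigl(f\varphi+\nu\cdot\nabla\varphi\bigr)\,dx
\end{equation}
for every Lipschitz function $\varphi\ge0$ which vanishes outside $B\cap E_t$ for some $t$.

Using the kernels of $\R^d$, we write $\delta g=\dive\mathbf b+b_0$, with $\mathbf b=\delta\nabla K_{1/\eps}*g$ and $b_0=\delta\rho_{1/\eps}*g$. By \eqref{MZ}, $\mathbf b\prec\delta$ and $b_0\prec\delta\eps^{d/2}$. Hence the event
\begin{equation}\label{good}
G=\bigl\{\,|\delta g|+|\mathbf b|+\eps^{-1}|b_0|\le\eps^{(1-a)/2}\ \text{ in }B\,\bigr\}
\end{equation}
has overwhelming probability. On $G$ we have $f\ge\eps F+\delta g$ in $B$, and every set $A\subset B$ of finite perimeter satisfies
\begin{equation}\label{vol}
\int_Af\le\tfrac12P(A)+C\eps|A|+2|A\setminus B_{L-2}|.
\end{equation}

\begin{prop}\label{p:est}
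Let $K\ge8$ be fixed. On $G$ the following hold for all $t\ge0$, with constants independent of $t$ and $K$.
\begin{itemize}
\item[(i)] $\mu(\Omega)+P(E_t)\le CL^n$.
\item[(ii)] $|E_t\cap B_s(x)|\ge cs^d$ for $x\in E_t$ and $8\le s\le cL$.
\item[(iii)] $|\{0<\dd_t\le K\}\cap B_s(x)|\le CKs^n$ for all $x$ and $K\le s\le L$.
\item[(iv)] If $Z=E_{t+\tau}\setminus E_t$, then $K\,|Z\cap\{\dd_t>K\}|\le4\tau\mu(Z)$.
\end{itemize}
\end{prop}

\begin{proof}
In (i)--(iii) we may assume $t>0$. Let $O=B\cap B_s(x)$ and $A=E_t\cap O$. We use \eqref{weak} with $\varphi=\zeta(w)\min\{1,\dist(\cdot,\R^d\setminus O)/\gamma\}$, where $\zeta$ decreases linearly from $1$ to $0$ on $[t,t+\gamma']$. We let $\gamma'\to0$, using the coarea formula and the lower semicontinuity of the perimeter, and then $\gamma\to0$. The result is
\begin{equation}\label{basic}
\mu(A)+P(E_t;O)\le\int_Af+\liminf_{\gamma\to0}\frac{|A\cap\{\dist(\cdot,\partial O)<\gamma\}|}{\gamma}.
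\end{equation}
The last term is at most $P(O)\le Cs^n$, since $O$ is convex. As $P(A)\le P(E_t;O)+P(O)$, inequality \eqref{vol} yields
\begin{equation}\label{area}
\mu(A)+P(E_t;B_s(x))\le Cs^n\qquad\text{for } s\le4L .
\end{equation}
This proves (i).

(ii) Suppose that $w(x)<t$ and $B_s(x)\subset B_{L-2}$, and let $m(s)=|E_t\cap B_s(x)|>0$. For a.e.\ $s$ the last term in \eqref{basic} equals $m'(s)$, and $P(A)=P(E_t;O)+m'(s)$. From \eqref{vol} and the isoperimetric inequality,
\[
c\,m^{n/d}\le P(A)\le4m'+C\eps m .
\]
For $s\le cL$ the last term can be absorbed, and integrating we get $m(s)\ge cs^d$. The case $w(x)=t$ follows by letting $t'\downarrow t$. This gives (ii) when $B_{s/2}(x)\subset B_{L-2}$. Otherwise $B_s(x)\setminus B$ contains a ball of radius $s/8$.

(iii) If $\dd_t(x')\le K$, then $|E_t\cap B_{2K}(x')|\ge cK^d$ by (ii). The relative isoperimetric inequality gives
\[
|B_{2K}(x')\setminus E_t|\le CK\,P(E_t;B_{2K}(x')).
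\]
We sum over a maximal $K$--separated set of such points in $B_s(x)$, and use \eqref{area}.

(iv) Let $\dd=\min\{\dd_t,K\}$. We have $f\dd\le2$, because $f\le1/K$ in $B_{L-2}$, while $\dd\le2$ and $f\le1$ elsewhere. Using \eqref{weak} with $\varphi=\dd^2(t+\tau-w)_+$, and $\mu\ge0$, we find $\int_Z\dd^2|\nabla w|\le4\tau\int_Z\dd$. Therefore
\[
\Bigl(\int_Z\dd\Bigr)^2\le\int_Z\dd^2|\nabla w|\int_Z\frac1{|\nabla w|}\le4\tau\mu(Z)\int_Z\dd ,
\]
and (iv) follows.
\end{proof}

The next estimate shows that an additional force, placed ahead of a moving front, must be largely dissipated. Given a cube $Q$, let $Q^*$ be the concentric cube with triple side. For $t\ge\tau>0$ we set
\[
\mathcal D(Q,t,\tau)=\mu\bigl(Q^*\cap\{t-\tau<w<t+2\tau\}\bigr).
\]

\begin{prop}[Additional dissipation]\label{p:diss}
Let $f'\ge f$ be obtained from another medium, with $f'=f$ in a neighborhood of $E_t$, and mark with a prime the corresponding objects. If $Q$ has side $R$, then
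\[
\mathcal D'(Q,t,\tau)\ge\frac12\int_{Q\cap(E_{t+\tau}\setminus E_t)}(f'-f)\,dx-\frac{C\tau}{R^2}\,\mathcal D(Q,t,\tau).
\]
\end{prop}

\begin{proof}
By (F1) we have $w'\le w$. By Proposition \ref{p:cal}(ii), the two flows coincide up to time $t$, and $\nu'=\nu$ a.e.\ in $\Omega\cap E_t$.

Let $\zeta$ be the continuous function which vanishes outside $(t-\tau,t+2\tau)$, equals $1$ at $t$, and is affine on $[t-\tau,t]$ and on $[t,t+2\tau]$. Let $0\le\eta\le1$ be supported in the interior of $Q^*$, with $\eta=1$ on $Q$ and $|\nabla\eta|\le C/R$. The function $\varphi=\eta^2\zeta(w)$ is admissible in \eqref{weak} for both flows, and $t-\tau<w'<t+2\tau$ wherever $\varphi>0$. Subtracting the two identities,
\[
\mathcal D'\ge\int\varphi\,d\mu'-\int\varphi\,d\mu=\int(f'-f)\varphi\,dx+\int_{\{t<w<t+2\tau\}}(\nu'-\nu)\cdot\nabla\varphi\,dx .
\]
Since $1-\nu\cdot\nu'=|\nu'-\nu|^2/2$, the last integrand is at least
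\[
\frac{\eta^2|\nabla w|}{4\tau}\,|\nu'-\nu|^2-2\eta|\nabla\eta|\,|\nu'-\nu|\ \ge\ -\frac{4\tau|\nabla\eta|^2}{|\nabla w|}.
\]
We conclude by recalling that $|\nabla w|^{-1}dx\le\mu$, and that $\varphi\ge1/2$ on $Q\cap(E_{t+\tau}\setminus E_t)$.
\end{proof}

It remains to produce such an additional force without changing much the law of the medium. By a \emph{cell} we mean a closed unit cube with integer vertices.

\begin{prop}[Perturbation of the medium]\label{p:pert}
Assume (H4). There are a constant $M_0$ and a random set $\Sigma\subset\{|g|\le M_0\}$ such that $\one_\Sigma$ is stationary, has finite range of dependence and positive mean, and the following holds. If $S$ is a union of $s\ge1$ cells, then on a larger probability space there is a noise $\xi'$, with associated field $g'$, such that:
\begin{itemize}
\item[(a)] $\xi'=\xi$ outside $S$, and $g'\ge g$;
\item[(b)] the law of $\xi'$ has a density $\mathcal Z$ with respect to the law of $\xi$, which depends only on the noise in $S$, and $\E\mathcal Z^2\le C$;
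\item[(c)] if $Y\subset\Sigma$ is determined by $\xi$, then on the event where $Y+B_1\subset S$ and $|Y|\ge\gamma s$,
\[
\P\Bigl(\int_Y\min\{g'-g,1\}\,dx\ge c_\gamma\sqrt s\ \Big|\ \xi\Bigr)\ge c_\gamma .
\]
\end{itemize}
Here $\gamma\in(0,1)$ is arbitrary, and the constants $C$ and $c_\gamma>0$ do not depend on $S$.
\end{prop}

\begin{proof}
In case (G) we take $\Sigma=\{|g|\le1\}$ and $\xi'=\xi+s^{-1/2}\one_S$. The Cameron--Martin formula gives $\E\mathcal Z^2=e$, and $g'-g=s^{-1/2}\int b$ on $Y$.

In case (P), let $\iota$ be the intensity of $\xi$. If $\mathsf G$ is nondecreasing, we add an independent Poisson process of intensity $\iota s^{-1/2}$ in $S$. We let $\Sigma$ consist of the points $x$ such that $|g(x)|\le M_0$, and such that the set of points whose addition increases $g(x)$ by at least $1/M_0$ has measure at least $1/M_0$.

If $\mathsf G$ is nonincreasing, we delete each point of $\xi$ in $S$ independently with probability $s^{-1/2}$. We let $\Sigma$ consist of the points $x$ such that $|g(x)|\le M_0$, and such that the deletion of some point increases $g(x)$ by at least $1/M_0$.

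In both cases $\E\mathcal Z^2=e^\iota$. Since $\mathsf G$ is not constant, the Poincar\'e inequality and the Mecke formula \cite{LP} give $\P(0\in\Sigma)>0$ for $M_0$ large.

We now condition on $\xi$. The variables $X(x)=\min\{g'(x)-g(x),1\}$ take values in $[0,1]$, and they are independent at points at distance larger than $2$. By monotonicity, their mean is at least $cs^{-1/2}$ for $x\in Y$. Hence $\int_YX$ has mean at least $c\gamma\sqrt s\ge c\gamma$, and variance at most $C$ times its mean. The Paley--Zygmund inequality gives (c).
\end{proof}

\section{Forced flows and their effective motion}\label{s:motion}

In this section $u_0$ is any continuous function which is constant outside a compact set, and $u^\eps$ is the level set solution of \eqref{law} starting from $u_0$.

\begin{teor}[Effective motion below the threshold]\label{t:hom}
Assume (H1)--(H3), and let $0\le\sigma\le\eps^{-a}$ with
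\[
0\le a<\min\Bigl\{\frac{d-1}4,\,1\Bigr\}.
\]
Then, as $\eps\to0$, $u^\eps$ converges in probability, locally uniformly in $\R^d\times[0,\infty)$, to the level set solution $u$ of $v=-\kappa+F$ starting from $u_0$.
\end{teor}

\begin{proof}
It is enough to prove almost sure convergence along summable sequences of values of $\eps$. By the Borel--Cantelli lemma we may assume that, for every $\Lambda$, the conclusion of Proposition \ref{p:curved} holds for all small $\eps$, both for $g$ and for $-g$. The rest of the proof is deterministic.

\medskip
\noindent Step 1 (contact with a smooth front).
Let $\phi$ be smooth near $(x_0,t_0)$, with $\nabla\phi(x_0,t_0)\ne0$. Suppose that, along a subsequence, there are subflows $E^\eps$ of \eqref{law} and points $(x_\eps,t_\eps)\to(x_0,t_0)$ at which $\phi$ attains its maximum on
\[
\mathcal E_\eps=E^\eps\cap\bigl(\overline B_{r_\eps}(x_\eps)\times[t_\eps-r_\eps^2,t_\eps]\bigr).
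\]
Suppose also that $\mathcal E_\eps$ contains no point at the initial time. We claim that
\begin{equation}\label{contact}
-\phi_t\le|\nabla\phi|\,(F-\kappa[\phi])\qquad\text{at }(x_0,t_0).
\end{equation}

Evaluating at $(x_\eps,t_\eps)$, set
\[
e=\frac{\nabla\phi}{|\nabla\phi|},\qquad \Pi=I-e\otimes e,\qquad A=\frac{\Pi\,\nabla^2\phi\,\Pi}{|\nabla\phi|},\qquad v_\eps=-\frac{\phi_t}{|\nabla\phi|},
\]
so that $\tr A=\kappa[\phi]$. Write $h=x-x_\eps$ and $s=t-t_\eps\le0$. By Taylor's formula, on $\mathcal E_\eps$ we have
\[
e\cdot h+\tfrac12Ah\cdot h-v_\eps s\le Cr_\eps|e\cdot h|+Cr_\eps^3 .
\]
It follows that $e\cdot h\le Cr_\eps^2$. It also follows that the left hand side is at most $Cr_\eps^3$, since it is negative unless $|e\cdot h|\le Cr_\eps^2$.

Fix $\gamma>0$. Let $W$ be given by Proposition \ref{p:curved} for $(x_\eps,e,A-2\gamma\Pi)$, and let $\Psi=W-(v_\eps-\gamma)s$. Then $\Psi(x_\eps,t_\eps)=o(r_\eps^2)$, while
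\[
\Psi\le-\gamma\bigl(|\Pi h|^2+|s|\bigr)+o(r_\eps^2)\qquad\text{on }\mathcal E_\eps .
\]
At the points of $\mathcal E_\eps$ with $|h|=r_\eps$ and $|\Pi h|<r_\eps/2$ we have $e\cdot h\le-r_\eps/2$, hence $\Psi\le-r_\eps/4$. Consequently, the maximum of $\Psi$ on $\mathcal E_\eps$ is attained at a point with $|h|<r_\eps$ and $s>-r_\eps^2$. There (F2) gives
\[
\frac{v_\eps-\gamma}{|\nabla W|}\le F+\sigma g(x/\eps)-\kappa[W]=F-\tr A+2n\gamma+o(1).
\]
Letting $\eps\to0$ and then $\gamma\to0$, we get \eqref{contact}.

\medskip
\noindent Step 2 (comparison with balls).
Let $r|F|<1$, and suppose that $u^\eps(\cdot,t_1)<c_1$ on $\overline B_r(x_1)$ for small $\eps$. We claim that, for small $\eps$,
\begin{equation}\label{ball}
u^\eps<c_1\qquad\text{on }\ \overline B_{r/4}(x_1)\times\Bigl[t_1,\,t_1+\frac{r^2}{16d}\Bigr].
\end{equation}
Take $t_1$ as initial time, and let $E^\eps=\{u^\eps\ge c_1\}$ and
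\[
\phi=R(t)-|x-x_1|,\qquad R(t)^2=\frac{r^2}4-2d(t-t_1).
\]
If \eqref{ball} fails along a subsequence, there is a first time at which $E^\eps$ meets $\{\phi\ge0\}$. By (F3), $\phi=0$ at the contact points. Step 1 then gives $d/R\le F+n/R$ for some $R\le r/2$, which is impossible.

Similarly, let $u_0=c_0$ outside $B_{R_0}$. We apply the same argument to $\phi=|x|-R_0-1-(|F|+1)t$ and to the sets $\{u^\eps\ge c\}$, with $c>c_0$ possibly depending on $\eps$. It shows that $u^\eps\le c_0$ on $\{\phi\ge0\}$, on every bounded time interval and for small $\eps$.

\medskip
\noindent Step 3 (conclusion).
The functions $u^\eps$ are uniformly bounded. Let $\overline u$ be their upper half--relaxed limit. By Step 2, $\overline u(\cdot,0)\le u_0$, and $\overline u\le c_0$ outside a ball growing linearly in time.

Suppose that $\overline u-\phi$ has a strict local maximum at $(x_0,t_0)$, with $t_0>0$. If $\nabla\phi(x_0,t_0)\ne0$, we choose maximum points $(x_\eps,t_\eps)\to(x_0,t_0)$ of $u^\eps-\phi$ in a fixed neighborhood. Step 1, applied to $-\phi$ and $E^\eps=\{u^\eps\ge u^\eps(x_\eps,t_\eps)\}$, gives $\phi_t\le|\nabla\phi|(\kappa[\phi]+F)$.

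Suppose now that $\nabla\phi=0$, $\nabla^2\phi=0$ and $\phi_t>0$ at $(x_0,t_0)$. For small $r$ and $t_1=t_0-r^2/(32d)$, there is $c_1<\overline u(x_0,t_0)$ such that $\overline u(\cdot,t_1)<c_1$ on $\overline B_r(x_0)$. Then \eqref{ball} gives $\overline u(x_0,t_0)\le c_1$, a contradiction.

Thus $\overline u$ is a subsolution of the limit equation, and $\overline u\le u$ by comparison. The same argument for $-u^\eps$, $-F$ and $-g$ shows that the lower half--relaxed limit is at least $u$.
\end{proof}

\begin{rk}[Two--phase media]
For bounded amplitude, Theorem \ref{t:hom} also settles discontinuous media. Let $g$ be the two--phase medium of Section \ref{s:sett}, with values $\alpha<\beta$, not mollified and with mean $\bar g$. Enlarging or reducing the balls by $2\eta$ and mollifying at scale $\eta$, we obtain smooth fields $g_\eta^-\le g\le g_\eta^+$, whose means tend to $\bar g$ as $\eta\to0$. By comparison, every viscosity solution of $v=-\kappa+g(x/\eps)$ lies between the solutions for $g_\eta^\pm$. Since the limit solution depends continuously on $F$, the effective law is $v=-\kappa+\bar g$. This is the gradient flow of the limit energy, and no pinned edges such as those of \cite{MN} appear.
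\end{rk}

\begin{teor}[Effective motion above the threshold]\label{t:freeze}
Assume (H1)--(H4) and \eqref{amp}, and suppose that
\[
\Lambda_\eps:=\sigma\,\eps^{(d-1)/4}\to\infty\qquad\text{as }\eps\to0 .
\]
Then, for every $F\in\R$, $u^\eps$ converges in probability, locally uniformly in $\R^d\times[0,\infty)$, to the stationary function $u_0$.
\end{teor}

\begin{proof}
We fix $r,T>0$ and use the variables and the notation of Section \ref{s:cal}.

\medskip
\noindent Step 1 (reduction to a volume estimate).
It suffices to prove that
\begin{equation}\label{goal}
\E\bigl[\one_G\,|B\cap E_{T/\eps^2}|\bigr]=o(L^d).
\end{equation}
Indeed, by Proposition \ref{p:est}(ii), \eqref{goal} implies that $E_{T/\eps^2}\cap B_{L/2}=\emptyset$ with probability tending to $1$. Consider a subflow of $v=-\kappa+\eps F+\delta g$ which initially does not meet $B$. On $G$, its union with the stationary subflow $\R^d\setminus B$ is a subflow for $f$, and is therefore contained in $E$.

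In macroscopic variables, and by stationarity, this gives the following for each $x_1$. If $u_0<c_1$ on $B_r(x_1)$, then $u^\eps<c_1$ on $B_{r/2}(x_1)\times[0,T]$ with probability tending to $1$. The same holds for $-u^\eps$. Covering a compact set by finitely many small balls, and using the continuity of $u_0$, we obtain the theorem.

\medskip
\noindent Step 2 (decomposition of the swept region).
Let $K_0=8+\sqrt d$ and $h\ge K_0$. In this step the constants do not depend on $h$. Set
\[
K=h^2,\qquad \tau=h/\eps,\qquad t_k=k\tau,\qquad N=\lceil T/(h\eps)\rceil\le CL/h .
\]
For $0\le k<N$ let $Z_k=E_{t_{k+1}}\setminus E_{t_k}$ and $\dd_k=\dd_{t_k}$. On $G$, Proposition \ref{p:est} gives
\[
|Z_0\cap\{\dd_0\le K\}|+\sum_k|Z_k\cap\{\dd_k\le K_0\}|+\sum_k|Z_k\cap\{\dd_k>K\}|\le\frac{C}{h}\,L^d .
\]

Let $\Sigma$ be given by Proposition \ref{p:pert}, $p_0=\P(0\in\Sigma)$ and $\ell=\sqrt h$. Since $\|\one_{Z_k}-\rho_\ell*\one_{Z_k}\|_{L^1}\le\ell P(Z_k)\le C\ell L^n$ on $G$, we have
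\[
p_0\sum_k|Z_k|\le\sum_k|Z_k\cap\Sigma|+CN\ell L^n+\int_B|\rho_\ell*\one_\Sigma-p_0|\,dx .
\]
By \eqref{MZ}, the last term has expectation at most $C\ell^{-d/2}L^d$.

Let $Q$ run over the cubes of side $R=\lceil\eps^{-1/2}\rceil$ with vertices in $R\mathbb Z^d$. For $1\le k<N$ set
\[
Y=Y_{k,Q}=Q\cap Z_k\cap\Sigma\cap\{K_0<\dd_k\le K\}.
\]
The previous estimates give
\[
p_0\,\E\bigl[\one_G|B\cap E_{t_N}|\bigr]\le\E\Bigl[\one_G\sum_{k,Q}|Y|\Bigr]+\frac{C}{\sqrt h}\,L^d .
\]
Since $h$ is arbitrary, \eqref{goal} follows once we prove that, for fixed $h$,
\begin{equation}\label{goal2}
\E\Bigl[\one_G\sum_{k,Q}|Y|\Bigr]=o(L^d).
\end{equation}
From now on the constants may depend on $h$.

\medskip
\noindent Step 3 (the unexplored layer).
Let $\mathcal C_k$ be the union of the cells which meet $\{\dd_k\le2\}$. This random set takes finitely many values. For each value $\mathcal C$, the event $\{\mathcal C_k=\mathcal C\}$ depends only on the noise in $\mathcal C$. Indeed, on this event a change of the noise outside $\mathcal C$ does not affect $f$ on $\{\dd_k<1\}$, and Proposition \ref{p:cal}(ii) applies.

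Let $S=S_{k,Q}$ be the union of the cells in $Q^*$ which are not contained in $\mathcal C_k$ and have distance at most $K$ from it. Let $s=|S|$ and $\mathcal D=\mathcal D(Q,t_k,\tau)$. The set $S$ is a function of $\mathcal C_k$, and
\[
Y+B_1\subset S\subset\{2<\dd_k\le K+2+2\sqrt d\}.
\]
By Proposition \ref{p:est}(i) and (iii), on $G$ we have
\begin{equation}\label{count}
s\le CR^n,\qquad \sum_{k,Q}s\le CL^d,\qquad \sum_{k,Q}\mathcal D\le CL^n\le C\eps L^d .
\end{equation}
Outside $G$ we still have $\sum s\le CL^{d+1}$. Since $G$ has overwhelming probability, $\E\sum s\le CL^d$.

Fix $\gamma\in(0,1)$. We say that the pair $(k,Q)$ is \emph{active} if $G$ occurs and
\[
s\ge1,\qquad |Y|\ge\gamma s,\qquad \mathcal D\le\eps s/\gamma .
\]
Recall that $|Y|\le s$. On $G$, a pair which is not active satisfies $|Y|\le\gamma s+\gamma\mathcal D/\eps$. By \eqref{count}, these pairs contribute at most $C\gamma L^d$ to \eqref{goal2}. It is therefore enough to show that, for fixed $\gamma$,
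\begin{equation}\label{goal3}
\E\sum_{k,Q}s\,\one_{\{(k,Q)\text{ active}\}}=o(L^d).
\end{equation}
The constants may now depend also on $\gamma$.

\medskip
\noindent Step 4 (change of measure).
Fix $(k,Q)$ and a value $\mathcal C$ of $\mathcal C_k$ for which $s\ge1$. This determines $S$. Let $\xi'$ be the perturbed noise given by Proposition \ref{p:pert}.

On the event $\{\mathcal C_k=\mathcal C\}$ we have $f'\ge f$, and $f'=f$ on $\{\dd_k<1\}$. In particular $\mathcal C_k'=\mathcal C$. Moreover $Y\subset B_{L-2}$ and $|g|\le M_0$ on $Y$, so that $f'-f\ge\delta\min\{g'-g,1\}$ on $Y$.

Suppose in addition that $(k,Q)$ is active. Since $\tau/R^2\le h$, Propositions \ref{p:diss} and \ref{p:pert}(c) show that, with probability at least $c$ given $\xi$,
\[
\mathcal D'\ge c\,\delta\sqrt s-C\eps s\ge\bigl(c\,\delta R^{-n/2}-C\eps\bigr)s\ge c_0\Lambda_\eps\,\eps s .
\]
Here we used $s\le CR^n$, $\delta R^{-n/2}\ge c\,\eps\Lambda_\eps$, and $\Lambda_\eps\to\infty$.

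Let $\mathcal A=\mathcal A_{k,Q}$ be the event $\{\mathcal D\ge c_0\Lambda_\eps\eps s\}$. The density $\mathcal Z$ depends only on the noise in $S$, hence it is independent of $\{\mathcal C_k=\mathcal C\}$. By Proposition \ref{p:pert}(b) and the Cauchy--Schwarz inequality,
\begin{align*}
c\,\P\bigl((k,Q)\text{ active},\ \mathcal C_k=\mathcal C\bigr)
&\le\P\bigl(\mathcal D'\ge c_0\Lambda_\eps\eps s,\ \mathcal C'_k=\mathcal C\bigr)
=\E\bigl[\mathcal Z\,\one_{\mathcal A}\,\one_{\{\mathcal C_k=\mathcal C\}}\bigr]\\
&\le C\,\P(\mathcal C_k=\mathcal C)^{1/2}\,\P\bigl(\mathcal A\cap\{\mathcal C_k=\mathcal C\}\bigr)^{1/2}.
\end{align*}
We multiply by $s$, sum over $\mathcal C$, $k$ and $Q$, and apply the Cauchy--Schwarz inequality again:
\[
\E\sum_{k,Q}s\,\one_{\{(k,Q)\text{ active}\}}\le C\Bigl(\E\sum_{k,Q}s\Bigr)^{1/2}\Bigl(\E\sum_{k,Q}s\,\one_{\mathcal A}\Bigr)^{1/2}.
\]
On $G$, the bound on the total dissipation in \eqref{count} gives
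\[
\sum_{k,Q}s\,\one_{\mathcal A}\le\frac1{c_0\Lambda_\eps\eps}\sum_{k,Q}\mathcal D\le\frac{CL^d}{\Lambda_\eps},
\]
while the complement of $G$ contributes $o(1)$ to the expectation. Since $\Lambda_\eps\to\infty$, this proves \eqref{goal3}.
\end{proof}

\end{document}
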